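\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3.2cm]{geometry}
\usepackage{hyperref}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\pd}{\partial}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\arcosh}{arcosh}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\title{Sharp Remez inequality in $L^p$}
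\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Remez inequality, and its extension to convex bodies by Brudnyi and Ganzburg, bound the maximum of a polynomial by its maximum outside an exceptional set of given measure. We find the sharp form of these inequalities when both maxima are replaced by $L^p$ norms, $0<p<\infty$. On an interval the worst exceptional set is a subinterval at one of the ends. Among convex bodies the worst case is a cone with a cap at its vertex, and among log-concave measures it is the exponential distribution. For trigonometric polynomials the worst set is an arc, and for entire functions of exponential type it is an interval. The last statement is the $L^p$ form of the Donoho--Stark conjecture. The proofs rest on the fact that the second variation of the problem is diagonal in the slit lengths of a comb domain.
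\end{abstract}

\section{Introduction}

The integral Remez-type inequalities of Erd\'elyi \cite{Erd}, Ganzburg \cite{Gan} and others lead to the following problem. Throughout, $n\ge1$, $0<p<\infty$ and $0<\delta<1$. Polynomials have complex coefficients, and $|A|$ is the Lebesgue measure of $A$.

\begin{problem}\label{prob}
Find the least $\lambda$ such that
\begin{equation}\label{eq:conc}
\int_A|P|^p\,\dd x\le\lambda\int_K|P|^p\,\dd x
\end{equation}
for every convex body $K\subset\bbR^d$, every measurable $A\subset K$ with $|A|\le\delta|K|$, and every polynomial $P$ of degree at most $n$. For which sets is this value attained?
\end{problem}

Three comments will put the question in context.
\begin{enumerate}
\item With $E=K\setminus A$, inequality \eqref{eq:conc} takes the usual Remez form
\begin{equation}\label{eq:remez}
\int_K|P|^p\,\dd x\le\frac1{1-\lambda}\int_E|P|^p\,\dd x,\qquad |E|\ge(1-\delta)|K|.
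\end{equation}
\item For the uniform norm the answer is classical. The best constant is
$$
\mathfrak T_n\left(\frac{1+\delta^{1/d}}{1-\delta^{1/d}}\right),
$$
where $\mathfrak T_n$ is the Chebyshev polynomial. This is due to Remez \cite{Rem} for $d=1$ and to Brudnyi and Ganzburg \cite{BG} in general.
\item For a given $P$ the best set $A$ is a superlevel set of $|P|$, which may have many components. One cannot join them by symmetrization, since a rearrangement of $|P|$ is in general not the modulus of a polynomial.
\end{enumerate}

For finite $p$ there are many estimates of the type \eqref{eq:remez}, see \cite{Erd,Gan} and the dimension-free theory in \cite{CW,NSV,Fra}. They come from pointwise or distributional bounds. To our knowledge the best constant and the extremal sets have not been determined for any finite $p$, even when $d=1$.

The best known question of this kind concerns band-limited functions. Donoho and Stark conjectured that, among all sets of given measure, an interval can carry the largest share of the $L^2$ norm, and they proved this for small time--bandwidth product \cite{DS1,DS2}. Abreu and Speckbacher \cite{AS} recently settled this $L^2$ problem, first for polynomials on the circle and then on the line by a limit. The uniform norm on the circle was treated by Tikhonov and Yuditskii \cite{TY}. For $p=1$, the least measure of a set that carries half of the norm was studied in \cite{BKP}. Malykhin and Ryutin \cite{MR} found it for entire functions and for trigonometric polynomials of sufficiently large degree; see also \cite[Section 6.4]{Gor}.

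We solve Problem \ref{prob} and its counterparts on the circle and the line for all $p$. Let $\cP_n$ be the space of polynomials of one variable of degree at most $n$.

\begin{definition}
Let $\dd\mu_d=d\,x^{d-1}\dd x$, a probability measure on $[0,1]$. We put
$$
\Lambda_d=\max_{P\in\cP_n\setminus\{0\}}
\frac{\int_0^{\delta^{1/d}}|P|^p\,\dd\mu_d}{\int_0^1|P|^p\,\dd\mu_d},
\qquad
\Lambda_\infty=\max_{P\in\cP_n\setminus\{0\}}
\frac{\int_{\log(1/\delta)}^\infty|P|^pe^{-x}\,\dd x}{\int_0^\infty|P|^pe^{-x}\,\dd x}.
$$
\end{definition}

Our main result is proved in Section \ref{sec:main}.

\begin{theorem}\label{thm:convex}
The least constant in Problem \ref{prob} is $\Lambda_d$. It is attained when $K$ is a cone and $A$ is the cap cut off at its vertex by a hyperplane parallel to the base. If $d=1$ and equality holds in \eqref{eq:conc} with $\lambda=\Lambda_1$ and $P\ne0$, then, up to a null set, $A$ is an interval of length $\delta|K|$ adjacent to an end of $K$.
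\end{theorem}

\begin{corollary}\label{cor:logconcave}
Let $\mu$ be a probability measure on $\bbR^k$ with a log-concave density, and let $\mu(A)\le\delta$. Then
$\int_A|P|^p\,\dd\mu\le\Lambda_\infty\int|P|^p\,\dd\mu$
for every polynomial $P$ of degree at most $n$. Equality is attained for the exponential distribution.
\end{corollary}

We write $\bbT=\bbR/2\pi\bbZ$. Up to a unimodular factor, trigonometric polynomials of degree at most $m$ correspond to $n=2m$ in the next statement.

\begin{theorem}\label{thm:circle}
{\rm(a)} The maximum of
$$
\int_A|P(e^{ix})|^p\,\dd x\Big/\int_{\bbT}|P(e^{ix})|^p\,\dd x
$$
over $P\in\cP_n\setminus\{0\}$ and $A\subset\bbT$ with $|A|\le2\pi\delta$ is attained. Every maximizing set is, up to a null set, an arc of length $2\pi\delta$.

{\rm(b)} Let $f$ be an entire function of exponential type at most $\sigma$ with $\int_\bbR|f|^p\dd x=1$, and let $A\subset\bbR$, $|A|\le s<\infty$. Then there is an entire function $\tilde f$ of exponential type at most $\sigma$ such that
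$$
\int_\bbR|\tilde f|^p\,\dd x\le1,\qquad \int_{-s/2}^{s/2}|\tilde f|^p\,\dd x\ge\int_A|f|^p\,\dd x .
$$
\end{theorem}

For $p=2$ the inequalities in Theorem \ref{thm:circle} are those of \cite{AS}; our proof does not use that paper.

The constant $\Lambda_d$ is the value of a one-dimensional problem on two fixed intervals, and we do not have a closed formula for it in general. In Section \ref{sec:asym} we determine the growth of $(1-\Lambda_d)^{-1}$ in $n$ up to a bounded factor. There we also solve the half-norm problem in $L^1$ exactly, on the interval and on the circle, for every degree.

\section{Preliminaries}

Our method comes from the work of Eichinger and Yuditskii \cite{EY} on the pointwise Remez problem. Their argument has two ingredients:
\begin{itemize}
\item[(i)] an extremal polynomial is encoded by a comb, and changing one slit generates an explicit rational vector field on the real axis;
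\item[(ii)] if the set has superfluous gaps, then there are more slits to vary than constraints to keep, and a suitable combination of these fields removes a gap.
\end{itemize}

In the integral problem all admissible first variations vanish at an extremum, so (ii) cannot be used as it stands. We show that the \emph{second} variation is a diagonal quadratic form in the same fields, and that slits lying over the set $A$ contribute positive squares. There is only one constraint, the measure of $A$. Hence $A$ cannot have two components.

We describe the fields in Subsection \ref{sec:comb}. The other two subsections bring an extremal configuration into a position where they can be applied.

\subsection{Combs and their infinitesimal variations}\label{sec:comb}

Let $P$ be a real polynomial whose zeros $\xi_1<\dots<\xi_m$ all lie in $(0,1)$ and have multiplicities $m_j$. Put $\nu_j=pm_j$ and
\begin{equation}\label{eq:uL}
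u(x)=|P(x)|^p=C\prod_j|x-\xi_j|^{\nu_j},\qquad
L(z)=\sum_j\frac{\nu_j}{z-\xi_j}.
\end{equation}
Then $L=u'/u$ and $L'<0$ on the real axis away from the zeros. So there is exactly one critical point $c$ between two consecutive zeros, and it is a strict local maximum of $u$.

A branch of $\log P$ maps the upper half-plane onto a comb, namely a strip with parallel slits whose tips have real parts $\log|P(c)|$, see \cite{ErY}. If one tip is moved while the points $0,1,\infty$ are kept fixed, the generator of the transition maps is a multiple of $z(1-z)/(c-z)$. If instead the image of the endpoint $0$ slides along the side of the comb, the generator is a multiple of $1-z$. These are the fields of \cite[Section 2.3]{EY}, transferred to $[0,1]$. We use their combination
\begin{equation}\label{eq:v}
v(z)=\sigma_0(1-z)+\sigma_1\frac{z(1-z)}{c-z},\qquad \sigma_0,\sigma_1\in\bbR,
\end{equation}
and we need only the following property.

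\begin{lemma}\label{lem:field}
If $L(c)=0$, then there is a constant $\kappa$ such that
\begin{equation}\label{eq:field}
\sum_j\frac{\nu_jv(\xi_j)}{z-\xi_j}=L(z)v(z)-\kappa .
\end{equation}
\end{lemma}

\begin{proof}
The pole of $v$ is cancelled by the zero of $L$, and $Lv$ is bounded at infinity. So \eqref{eq:field} is the partial fraction expansion of $Lv$.
\end{proof}

In other words, if the zeros move with velocity $v$ and $C$ is suitably adjusted, then $\dot u+vu'=0$. The field carries the level sets of $u$ along with the zeros.

\subsection{Extremal configurations}\label{sec:config}

A \emph{needle} is a probability measure on a compact interval $[l,r]$ whose density is proportional to $\ell^{d-1}$, where $\ell$ is affine and positive on $(l,r)$. Affine images of needles, and their normalized restrictions to subintervals, are again needles.

A \emph{configuration} is a triple $(\mu,P,\chi)$, where $\mu$ is a needle, $P\in\cP_n\setminus\{0\}$, and $\chi$ is measurable with $0\le\chi\le1$ and $\int\chi\,\dd\mu\le\delta$. Its \emph{value} is $\int\chi|P|^p\dd\mu/\int|P|^p\dd\mu$. From now on $\lambda$ denotes the supremum of all values. Testing with $P=1-x$ gives $\lambda\ge\Lambda_d>\delta$.

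\begin{lemma}\label{lem:exist}
Extremal configurations exist. In each of them $P$ is not constant, and $\chi=\one_A$ almost everywhere, where
$$
A=\{x\in[l,r]:|P(x)|>t\},\qquad t>0,\qquad\mu(A)=\delta .
$$
Moreover, without changing $\mu$ and $\chi$, one can replace $P$ by a real polynomial with only real zeros so that the configuration remains extremal.
\end{lemma}

\begin{proof}
We may assume that $[l,r]=[0,1]$, that $\ell(x)=\beta x+(1-\beta)(1-x)$ with $0\le\beta\le1$, and that $P$ lies on the unit sphere of $\cP_n$. Existence follows from compactness in $\beta$ and $P$ and weak-$*$ compactness in $\chi$.

Since $\lambda>\delta$, the function $|P|$ is not constant. Its level sets are therefore finite, and there is $t>0$ with $\mu(A)=\delta$. We have
$$
\int(\one_A-\chi)|P|^p\,\dd\mu=\int(\one_A-\chi)(|P|^p-t^p)\,\dd\mu+t^p\Big(\delta-\int\chi\,\dd\mu\Big).
$$
The left side is nonpositive by extremality, and both terms on the right are nonnegative. Hence $\chi=\one_A$ almost everywhere.

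For the last claim we use a classical averaging device. Let $\zeta$ be a nonreal zero of $P$ and put $B(z)=(z-\bar\zeta)/(z-\zeta)$. For $|\tau|=1$ we have $(1+\tau B)P\in\cP_n$, so the continuous function
$$
\tau\mapsto\int(\one_A-\lambda)|P|^p\,|1+\tau B|^p\,\dd\mu
$$
is nonpositive. Since $|B|=1$ on $\bbR$, the mean of $|1+\tau B(x)|^p$ over the circle $|\tau|=1$ does not depend on $x$. Thus our function has mean zero and vanishes identically. So $(1+B)P$ is extremal, and it has one nonreal zero less than $P$. We repeat this step and finally divide by the leading coefficient.
\end{proof}

We write extremal configurations as $(\mu,P,A)$. Note that, by the lemma, a configuration with $\int\chi\,\dd\mu<\delta$ has value strictly less than $\lambda$.

\subsection{Reduction to the cone}

The splitting at the start of the next proof is standard in the localization method, cf.\ \cite{FG}. The displacement of zeros by a concave map is a weighted relative of the sliding of zeros in the classical proofs of the Remez inequality.

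\begin{lemma}\label{lem:cone}
Let $(\mu,P,A)$ be extremal, and let $P$ be real with only real zeros. After an affine change of the variable, $\mu=\mu_d$, all zeros of $P$ lie in $(0,1)$,
\begin{equation}\label{eq:F}
F(x):=\int_0^x(\one_A-\delta)\,\dd\mu_d>0\qquad\text{for }0<x<1,
\end{equation}
and
\begin{equation}\label{eq:end}
\lambda|P(1)|^p=\delta\,t^p .
\end{equation}
\end{lemma}

\begin{proof}
Put $F(x)=\int_l^x(\one_A-\delta)\,\dd\mu$ and $\dd\omega=(\one_A-\lambda)|P|^p\,\dd\mu$. The function $F$ is piecewise strictly monotone and vanishes at $l$ and $r$. Its zeros split $[l,r]$ into finitely many pieces. On each piece $A$ has relative measure $\delta$, so each piece has nonpositive $\omega$-measure. The total is zero, so every piece carries an extremal configuration with the same $P$.

Consider one piece, and denote it again by $[l,r]$. After a reflection we may assume that $F>0$ on $(l,r)$. For $l<x<r$ the relative measure of $A$ in $[x,r]$ is then less than $\delta$, and therefore
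$$
\omega([l,x])=-\omega([x,r])>0 .
$$
Let $\psi$ be positive, continuous, nonincreasing on $(l,r)$ and $|\omega|$-integrable. Then
\begin{equation}\label{eq:mult}
\int\psi\,\dd\omega=\int_0^\infty\omega(\{\psi>s\})\,\dd s>0\qquad\text{unless $\psi$ is constant.}
\end{equation}

If $P$ had a zero $\xi\le l$, then by \eqref{eq:mult} the polynomial $P(x)/(x-\xi)$ would have value greater than $\lambda$. If it had a zero $\xi>r$, the same would hold for $P(x)(r-x)/(\xi-x)$. So all zeros lie in $(l,r]$.

The map $H(x)=\mu([l,x])^{1/d}$ carries $\mu$ to $\mu_d$, and it is concave. Indeed, if $\ell$ is nonincreasing, then $H^d$ is already concave. If $\ell$ is increasing, then $H'$ is proportional to $(1-\ell(l)^d/\ell(x)^d)^{(1-d)/d}$, which is nonincreasing. Write $P(x)=P_0\prod(x-\xi)$, with repeated zeros, and put $Q(y)=P_0\prod(y-H(\xi))$. Then
$$
|Q(H(x))|^p=\psi(x)|P(x)|^p,\qquad\psi(x)=\prod_\xi\left(\frac{H(x)-H(\xi)}{x-\xi}\right)^p .
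$$
By concavity, each factor of $\psi$ is positive and nonincreasing. On the other hand,
$$
\int\psi\,\dd\omega=\int(\one_{H(A)}-\lambda)|Q|^p\,\dd\mu_d\le0 .
$$
By \eqref{eq:mult}, $\psi$ is constant. Hence each factor is constant and $H$ is affine. Thus we may assume that $[l,r]=[0,1]$ and $\mu=\mu_d$.

By \eqref{eq:F}, the set $A$ contains a right neighborhood of $0$ and misses a left neighborhood of $1$. Testing with $P(\rho x)$, we see that
$$
\rho\mapsto\int_{\rho A}|P|^p\,d\,x^{d-1}\dd x-\lambda\int_0^\rho|P|^p\,d\,x^{d-1}\dd x
$$
is nonpositive and vanishes at $\rho=1$. Since $|P|=t$ at the nonzero endpoints of $A$, the derivative at $\rho=1$ equals $d(\delta t^p-\lambda|P(1)|^p)$. This gives \eqref{eq:end}, and in particular $P(1)\ne0$.

We have shown that the interior of every piece contains all zeros of $P$. As $P$ is not constant, there is only one piece.
\end{proof}

\section{Reduction to one interval}\label{sec:main}

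This section contains the second variation argument. We apply it first to needles, which gives Theorem \ref{thm:convex}, and then to the circle.

\subsection{The second variation}

\begin{proposition}\label{prop:needle}
We have $\lambda=\Lambda_d$. In every extremal configuration, after an affine change of the variable, $\mu=\mu_d$ and $A=[0,\delta^{1/d})$ up to a null set. An extremal polynomial can be chosen real, with all zeros in $(\delta^{1/d},1)$.
\end{proposition}

By Lemmas \ref{lem:exist} and \ref{lem:cone} it suffices to consider a configuration as in Lemma \ref{lem:cone}. We normalize $t=1$ and use the notation \eqref{eq:uL}. The function $u$ decreases on $[0,\xi_1]$ and increases on $[\xi_m,1]$, so
$$
A=[0,b_0)\cup\bigcup_{k=1}^g(a_k,b_k),\qquad 0<b_0<a_1<\dots<b_g<1 .
$$
Each $(a_k,b_k)$ lies between two consecutive zeros and contains one critical point. We have to prove that $g=0$.

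Let $y$ run through the endpoints $b_0,a_1,\dots,b_g$. Put $s_y=1$ for the points $a_k$ and $s_y=-1$ for the points $b_k$. Then $u(y)=1$ and $\sum_ys_yy^d=-\delta$. Consequently,
\begin{equation}\label{eq:R}
R(z):=\sum_y\frac{s_yy^d}{z-y}+\frac{\delta}{z-1}=O(z^{-2}),\qquad z\to\infty .
\end{equation}

\begin{lemma}\label{lem:second}
Let $c\in A$ be a critical point of $u$, and let the field \eqref{eq:v} satisfy
\begin{equation}\label{eq:constraint}
\sum_ys_yy^{d-1}v(y)=0 .
\end{equation}
Then
\begin{equation}\label{eq:diag}
|L(0)|\,R(0)\,\sigma_0^2+c(1-c)^2|L'(c)|\,R(c)\,\sigma_1^2\le0 .
\end{equation}
\end{lemma}

\begin{proof}
We regard the zeros $\xi_j$, the endpoints $y$ and the right end $r$ of the needle as independent variables, and keep $C$ and the $\nu_j$ fixed. Let
$$
J=\int_0^r(\one_A-\lambda)\,u(x)\,x^{d-1}\dd x,\qquad M=\int_Ax^{d-1}\dd x,\qquad\cL=J-M .
$$
By Lemma \ref{lem:smooth} in the Appendix, $J$ is smooth near the given configuration. Moreover, $\pd_{\xi_j}J$ and $\pd_{\xi_j}\pd_{\xi_k}J$ for $j\neq k$ can be computed under the integral sign. Below, all derivatives are evaluated at the given configuration, where $r=1$ and $J=0$.

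We have $J\le0$ whenever $r=1$ and $M=\delta/d$. Therefore
$$
\pd_{\xi_j}J=-\nu_j\int_0^1\frac{(\one_A-\lambda)u\,x^{d-1}}{x-\xi_j}\,\dd x=0 .
$$
By partial fractions, as in the theory of polynomials of least $L^p$ deviation (cf.\ \cite{KS}), it follows that
\begin{equation}\label{eq:mixed}
\pd_{\xi_j}\pd_{\xi_k}J=\nu_j\nu_k\int_0^1\frac{(\one_A-\lambda)u\,x^{d-1}}{(x-\xi_j)(x-\xi_k)}\,\dd x=0,\qquad j\ne k .
\end{equation}
The identities $\pd_y\cL=-s_yy^{d-1}(u(y)-1)$ and $\pd_rJ=-\lambda r^{d-1}u(r)$ hold for all values of the variables. Together with \eqref{eq:end} they give $\pd_y\cL=0$ and
$$
\pd_y^2\cL=-s_yy^{d-1}L(y),\qquad
\pd_{\xi_j}\pd_yJ=\frac{s_yy^{d-1}\nu_j}{y-\xi_j},\qquad
\pd_{\xi_j}\pd_rJ=\frac{\delta\nu_j}{1-\xi_j}.
$$
Mixed derivatives with respect to two different endpoints vanish.

It remains to find $\pd_{\xi_j}^2J$. The function $\pd_{\xi_j}J$ is homogeneous in the whole set of variables and vanishes at our point. Euler's identity and \eqref{eq:mixed} yield
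$$
\xi_j\,\pd_{\xi_j}^2J=-\sum_yy\,\pd_y\pd_{\xi_j}J-\pd_r\pd_{\xi_j}J=\nu_jR(\xi_j).
$$

Now fix $r=1$ and move the zeros and the endpoints with velocities $v(\xi_j)$ and $v(y)$. By \eqref{eq:constraint}, this direction is tangent to the smooth hypersurface $M=\delta/d$. On this hypersurface $\cL$ has a local maximum at our point, and the full gradient of $\cL$ in the variables $\xi_j,y$ vanishes there. Hence the Hessian of $\cL$ in this direction is nonpositive. It equals
$$
D=\sum_j\frac{\nu_jR(\xi_j)}{\xi_j}v(\xi_j)^2
+2\sum_ys_yy^{d-1}v(y)\sum_j\frac{\nu_jv(\xi_j)}{y-\xi_j}
-\sum_ys_yy^{d-1}L(y)v(y)^2 .
$$
We insert \eqref{eq:field}. The constant $\kappa$ drops out by \eqref{eq:constraint}, and we obtain
$$
D=\sum_j\frac{\nu_jR(\xi_j)}{\xi_j}v(\xi_j)^2+\sum_ys_yy^{d-1}L(y)v(y)^2 .
$$
This is the sum of the residues of
$$
\frac{R(z)L(z)v(z)^2}{z}
$$
at the points $\xi_j$ and $y$. By \eqref{eq:R} this rational function is $O(z^{-2})$ at infinity. It is regular at $1$ because $v(1)=0$. Its only other possible poles are simple poles at $0$ and $c$. Therefore
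$$
D=-R(0)L(0)\,\sigma_0^2-c(1-c)^2R(c)L'(c)\,\sigma_1^2 .
$$
Since $L(0)<0$ and $L'(c)<0$, the inequality $D\le0$ is \eqref{eq:diag}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:needle}]
Suppose that $g\ge1$, and let $c$ be the critical point in the \emph{last} component $(a_g,b_g)$. Then
$$
R(c)=\sum_{k=1}^g\left(\frac{a_k^d}{c-a_k}-\frac{b_{k-1}^d}{c-b_{k-1}}\right)+\left(\frac{b_g^d}{b_g-c}-\frac{\delta}{1-c}\right).
$$
The terms of the sum are positive because $x^d/(c-x)$ increases on $[0,c)$. The last bracket is positive because $b_g^d\ge\mu_d(A)=\delta$ and $c<b_g<1$. Thus $R(c)>0$.

Next, $R(0)=-\sum_ys_yy^{d-1}-\delta$. For $d=1$ this equals $1-\delta>0$. For $d\ge2$ we integrate by parts and use \eqref{eq:F}:
$$
R(0)=(d-1)\int_0^1(\one_A-\delta)x^{d-2}\dd x=\frac{d-1}d\int_0^1\frac{F(x)}{x^2}\,\dd x>0 .
$$

Condition \eqref{eq:constraint} is a single homogeneous linear equation for $(\sigma_0,\sigma_1)$, so it has a nonzero solution. This contradicts \eqref{eq:diag}. Hence $g=0$ and $b_0=\delta^{1/d}$, and all the assertions follow.
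\end{proof}

\subsection{Convex bodies and log-concave measures}

We use the localization lemma of Lov\'asz and Simonovits, \cite[Lemma 2.5]{LS} and \cite[Lemma 2.1]{KLS}. It was applied to inequalities for polynomials in \cite{CW,NSV}.

\begin{theorem}[Localization lemma]\label{thm:loc}
Let $f_1,f_2$ be lower semicontinuous integrable functions on $\bbR^d$ with positive integrals. Then there are $z_0,z_1\in\bbR^d$ and an affine function $\ell\ge0$ on $[0,1]$ such that
$$
\int_0^1f_i\big((1-s)z_0+sz_1\big)\,\ell(s)^{d-1}\dd s>0,\qquad i=1,2 .
$$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
For $d=1$ everything is contained in Proposition \ref{prop:needle}. Let $d\ge2$, and suppose that \eqref{eq:conc} fails with $\lambda=\Lambda_d$. Shrinking $A$ slightly and approximating $\one_A$ in $L^1$, we find a continuous function $\chi$, $0\le\chi\le1$, such that
$$
f_1=(\chi-\Lambda_d)|P|^p\qquad\text{and}\qquad f_2=\delta-\chi
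$$
have positive integrals over $K$. Redefine both functions to be zero outside $K$ and a large negative constant on $\pd K$. They are then lower semicontinuous, and Theorem \ref{thm:loc} applies.

The resulting segment meets the interior of $K$, since otherwise the integrals would not be positive. By convexity, the parameters $s$ corresponding to interior points form an interval, and at most two values of $s$ correspond to boundary points. On the closure of this interval, the normalized measure $\ell^{d-1}\dd s$ and the restrictions of $P$ and $\chi$ form a configuration. Its value exceeds $\Lambda_d$, which contradicts Proposition \ref{prop:needle}.

If $K$ is a cone with vertex at the origin and base in $\{x_1=1\}$, then $x_1$ has distribution $\mu_d$ under the normalized volume of $K$. So equality holds for $A=K\cap\{x_1<\delta^{1/d}\}$ and a suitable polynomial in $x_1$.
\end{proof}

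\begin{proof}[Proof of Corollary \ref{cor:logconcave}]
First, $\Lambda_d\to\Lambda_\infty$ as $d\to\infty$. Indeed, the substitution $x=1-s/d$ turns $\mu_d$ into $(1-s/d)_+^{d-1}\dd s$ and $[0,\delta^{1/d}]$ into $\{s\ge d(1-\delta^{1/d})\}$. By dominated convergence, both integrals in the definition of $\Lambda_d$ converge, uniformly on the unit sphere of $\cP_n$.

Let $\dd\mu=e^{-V}\dd x$, with $V$ convex and lower semicontinuous. Since $\mu$ is finite, $V(x)\ge c_1|x|-c_2$ with $c_1>0$. By exhaustion of $A$ we may assume that $\mu(A)<\delta$. For large $N$ the set
$$
K_N=\{(x,x')\in\bbR^k\times\bbR^N:\ |x'|\le1-V(x)/N\}
$$
is a convex body. The projection of its volume to $\bbR^k$ has density proportional to $(1-V/N)_+^N$. This function is at most $e^{-V}$ and tends to $e^{-V}$. We apply Theorem \ref{thm:convex} to $K_N\cap(A\times\bbR^N)$ and let $N\to\infty$. The last assertion is the definition of $\Lambda_\infty$.
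\end{proof}

\subsection{The circle and the line}

\begin{proof}[Proof of Theorem \ref{thm:circle}{\rm(a)}]
In this proof $\lambda$ denotes the supremum in question. Again $\lambda>\delta$. As in Lemma \ref{lem:exist}, the supremum is attained, and each maximizing set is, up to a null set, of the form $A=\{x:|P(e^{ix})|>t\}$ with $|A|=2\pi\delta$.

Multiplying $P$ by a power of $z$, we may assume that $\deg P=n$. If $P(\zeta)=0$ and $|\zeta|\ne1$, we apply the averaging from Lemma \ref{lem:exist} with $B(z)=(1-\bar\zeta z)/(z-\zeta)$. The polynomial $(1+B)P$ is extremal for the same set, and in it $\zeta$ is replaced by a zero on the unit circle. So we may assume that all $n$ zeros lie on the circle and that $t=1$.

Put $\ct z=\frac12\cot\frac z2$. In place of \eqref{eq:uL} we have
$$
u(x)=|P(e^{ix})|^p=C\prod_j\Big|\sin\frac{x-\xi_j}2\Big|^{\nu_j},\qquad L(z)=\sum_j\nu_j\ct(z-\xi_j),
$$
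and $L'<0$ on the real axis. Each component of $A$ is an arc between two consecutive zeros and contains one critical point. Let $y$ run through the endpoints of these arcs, with $s_y=1$ at left endpoints and $s_y=-1$ at right endpoints. Put
$$
R(z)=\sum_ys_y\ct(z-y),\qquad J=\int_\bbT(\one_A-\lambda)u\,\dd x,\qquad\cL=J-|A| .
$$

We compute the derivatives as in Lemma \ref{lem:second}. We have $J=0$ and
$$
\pd_{\xi_j}J=-\nu_j\int_\bbT(\one_A-\lambda)u(x)\ct(x-\xi_j)\,\dd x=0 .
$$
The identity
$$
\ct(x-a)\ct(x-b)=\ct(a-b)\big(\ct(x-a)-\ct(x-b)\big)-\tfrac14
$$
then shows that $\pd_{\xi_j}\pd_{\xi_k}J=0$ for $j\ne k$. From $\pd_y\cL=-s_y(u(y)-1)$ we get $\pd_y\cL=0$ and
$$
\pd_y^2\cL=-s_yL(y),\qquad\pd_{\xi_j}\pd_yJ=s_y\nu_j\ct(y-\xi_j).
$$
Rotation invariance of $\pd_{\xi_j}J$ replaces Euler's identity and gives $\pd_{\xi_j}^2J=\nu_jR(\xi_j)$.

Suppose that $A$ has two components, with critical points $c_1$ and $c_2$. The corresponding variation of two slits of the periodic comb is
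$$
v(z)=\sigma_1\ct(z-c_1)+\sigma_2\ct(z-c_2).
$$
Choose $(\sigma_1,\sigma_2)\ne0$ so that $\sum_ys_yv(y)=0$. The function $Lv-\sum_j\nu_jv(\xi_j)\ct(z-\xi_j)$ is entire, periodic and bounded, hence constant. As before, it follows that the Hessian of $\cL$ in the direction of $v$ is nonpositive and equals
$$
D=\sum_j\nu_jR(\xi_j)v(\xi_j)^2+\sum_ys_yL(y)v(y)^2 .
$$
This is the sum of the residues of $RLv^2$ at the points $\xi_j$ and $y$. Since $\sum_ys_y=0$, the function $RLv^2$ tends to zero as $|\Im z|\to\infty$. The residue theorem in a period strip gives
$$
D=\sum_{k=1}^2|L'(c_k)|\,R(c_k)\,\sigma_k^2,\qquad\text{where}\quad
R(c_k)=\int_{\bbT\setminus A}\frac{\dd x}{4\sin^2\frac{x-c_k}2}>0 .
$$
Thus $D>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:circle}{\rm(b)}]
By the Plancherel--P\'olya theorem, $f$ is bounded on $\bbR$, see \cite[Section 6.7]{Boas}. Let $\varphi(x)=(\sin\pi x/\pi x)^2$, so that $\sum_{k\in\bbZ}\varphi(x+k)=1$. Consider the Levitan polynomials
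$$
f_T(x)=\sum_{k\in\bbZ}f(x+kT)\,\varphi(x/T+k).
$$
By Poisson summation, $f_T$ is a $T$-periodic trigonometric polynomial with frequencies at most $\sigma_T=\sigma+2\pi/T$ in modulus. Also $|f_T(x)-f(x)|\le2\|f\|_\infty(1-\varphi(x/T))$, so $f_T\to f$ pointwise as $T\to\infty$. Finally, $|f_T(x)|^p\le\sum_k|f(x+kT)|^p$. This follows from Jensen's inequality for $p\ge1$ and from subadditivity for $p<1$. Hence $\int_{-T/2}^{T/2}|f_T|^p\dd x\le1$.

Let $T$ be large. By part (a) there is a $T$-periodic trigonometric polynomial $\tilde f_T$, with the same bound on the frequencies, such that
$$
\int_{-T/2}^{T/2}|\tilde f_T|^p\,\dd x=1,\qquad
\int_{-s/2}^{s/2}|\tilde f_T|^p\,\dd x\ge\int_{A\cap[-T/2,T/2]}|f_T|^p\,\dd x .
$$
By Bernstein's inequality, $|\tilde f_T|\ge\frac12\|\tilde f_T\|_\infty$ on an interval of length $1/\sigma_T<T$. Therefore $|\tilde f_T(z)|\le2\sigma_T^{1/p}e^{\sigma_T|\Im z|}$. Along a sequence $T\to\infty$ these functions converge locally uniformly to an entire function $\tilde f$ of type at most $\sigma$. Both required inequalities follow from Fatou's lemma.
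\end{proof}

\section{Asymptotics and exact values}\label{sec:asym}

Once the extremal set is known, the best constant can be studied by classical means. For example, if $p=2$, then $\Lambda_d$ is the largest root of
$$
\det\left(\frac{\delta^{1+(j+k)/d}-\Lambda}{j+k+d}\right)_{j,k=0}^n=0 .
$$

\subsection{Growth of the constant}

\begin{theorem}
For fixed $p$, $d$ and $\delta$, the best constant in \eqref{eq:remez} satisfies
$$
\log\frac1{1-\Lambda_d}=np\log\frac{1+\delta^{1/(2d)}}{1-\delta^{1/(2d)}}-d\log n+O(1),\qquad n\to\infty .
$$
\end{theorem}

\begin{proof}
Let $a=\delta^{1/d}$ and $E=[a,1]$. For $x\le a$, the Green function of $\overline\bbC\setminus E$ with pole at infinity is
$$
G(x)=\arcosh\frac{1+a-2x}{1-a}.
$$
It is decreasing and concave, and $e^{G(0)}=(1+\sqrt a)/(1-\sqrt a)$. Thus
\begin{equation}\label{eq:G}
G(0)(1-x/a)\le G(x)\le G(0)-|G'(0)|x,\qquad0\le x\le a .
\end{equation}
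We must show that
$$
\frac{1}{1-\Lambda_d}-1=\max_P\frac{\int_0^a|P|^p\,\dd\mu_d}{\int_E|P|^p\,\dd\mu_d}
$$
is comparable to $n^{-d}e^{npG(0)}$.

The Chebyshev polynomial of $E$ is bounded by $1$ on $E$ and equals $\cosh nG\ge\frac12e^{nG}$ on $[0,a]$. Together with the left inequality in \eqref{eq:G}, this gives the lower bound.

For $x\in[0,a/2]$, the density $\rho_x$ of harmonic measure on $E$ is at most a constant multiple of $((y-a)(1-y))^{-1/2}$. So $\int_E\rho_x\log\rho_x\,\dd y$ is bounded above, uniformly in $x$. Subharmonicity of $\log|P|-nG$ and Jensen's inequality give
$$
\log|P(x)|^p-npG(x)\le\int_E\rho_x\log|P|^p\,\dd y\le\log\int_E|P|^p\,\dd y+\int_E\rho_x\log\rho_x\,\dd y .
$$
Hence $|P(x)|^p\le\mathrm{const}\cdot e^{npG(x)}\int_E|P|^p\dd\mu_d$ on $[0,a/2]$. The right inequality in \eqref{eq:G} now gives the required bound for the integral over $[0,a/2]$. For the extremal polynomial of Proposition \ref{prop:needle} we have $|P(x)|\le|P(a/2)|$ on $[a/2,a]$, so this part of the integral is exponentially smaller.
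\end{proof}

\subsection{Sets carrying half of the $L^1$ norm}

The second assertion below was proved in \cite{MR} for sufficiently large $m$.

\begin{corollary}
The least measure of a set $A\subset[-1,1]$ that carries at least half of the $L^1$ norm of a nonzero polynomial of degree at most $n$ is $1-\cos\frac{\pi}{n+2}$. For trigonometric polynomials of degree at most $m$ on $\bbT$ it is $\frac\pi{m+1}$, for every $m\ge1$.
\end{corollary}

\begin{proof}
Let $U_{n+1}$ be the Chebyshev polynomial of the second kind, and let $x_1=-\cos\frac\pi{n+2}$ be its least zero. The function $\varepsilon=\sgn U_{n+1}$ is orthogonal to $\cP_n$ on $[-1,1]$ and is constant on $A_0=[-1,x_1)$. By Proposition \ref{prop:needle}, for sets of measure $|A_0|$ the largest share is attained on $A_0$, by a real polynomial $P$ without zeros in $A_0$. For this polynomial
$$
\int_{A_0}|P|\,\dd x=\Big|\int_{A_0}\varepsilon P\,\dd x\Big|=\Big|\int_{x_1}^1\varepsilon P\,\dd x\Big|\le\int_{x_1}^1|P|\,\dd x .
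$$
Equality holds for $U_{n+1}(x)/(x-x_1)$. So the largest share is exactly $1/2$, and it is strictly less for smaller sets.

On the circle, take $\varepsilon=\sgn\cos(m+1)x$ and $A_0=(-h,h)$ with $h=\pi/(2m+2)$. By the proof of Theorem \ref{thm:circle}(a), an extremal polynomial can be chosen in the form $\prod_{j=1}^{2m}\sin\frac{x-\xi_j}2$, without zeros in $A_0$. This is a real trigonometric polynomial of degree $m$, so it is orthogonal to $\varepsilon$ and the same computation applies. Equality holds for $\cos((m+1)x)/(\cos x-\cos h)$.
\end{proof}

\appendix

\section{Lemma on differentiation with respect to the zeros}

For $p\le1$ the function $|x-\xi|^p$ cannot be differentiated twice in $\xi$ under the integral sign. This is why we obtained $\pd_{\xi_j}^2J$ from an invariance property. The following lemma justifies the differentiations that we did use.

\begin{lemma}\label{lem:smooth}
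Let $\alpha_i>-1$ and $\gamma_k\in\bbR$ be fixed, and let $\phi$ be a smooth function. Then
$$
I(x_0,\dots,x_N)=\sum_{k=1}^N\gamma_k\int_{x_{k-1}}^{x_k}\phi(x;x_0,\dots,x_N)\prod_{i=0}^N|x-x_i|^{\alpha_i}\,\dd x
$$
is smooth for $x_0<\dots<x_N$. Call an index $j$, $0<j<N$, regular if $\alpha_j>0$ and $\gamma_j=\gamma_{j+1}$. For distinct regular indices $i$ and $j$, the derivatives $\pd_{x_j}I$ and $\pd_{x_i}\pd_{x_j}I$ are obtained by differentiating the integrand.
\end{lemma}

\begin{proof}
In the $k$-th integral substitute $x=x_{k-1}+s(x_k-x_{k-1})$. The integrand becomes $s^{\alpha_{k-1}}(1-s)^{\alpha_k}$ times a function that is smooth in $s\in[0,1]$ and in all the $x_i$. This proves the first claim.

Let $j$ be regular. Then the $j$-th and $(j+1)$-st integrals combine into one whose limits do not involve $x_j$. For fixed $x$ the integrand is absolutely continuous in $x_j$, and
$$
\pd_{x_j}\big(\phi\,|x-x_j|^{\alpha_j}\big)=\sgn(x-x_j)\,|x-x_j|^{\alpha_j-1}\big((x-x_j)\pd_{x_j}\phi-\alpha_j\phi\big).
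$$
Integrating the differentiated integrand therefore gives a function $I_j$ of the same type as $I$, with $\alpha_j-1>-1$ in place of $\alpha_j$. In particular, $I_j$ is continuous. By Fubini's theorem $I$ is a primitive of $I_j$ in the variable $x_j$, so $\pd_{x_j}I=I_j$. The index $i$ is still regular for $I_j$, and the argument can be repeated.
\end{proof}

On the circle we cut $\bbT$ at a fixed point that is neither a zero nor an endpoint of $A$. On the resulting interval, $|\sin\frac{x-\xi}2|^\nu$ is $|x-\xi|^\nu$ times a smooth function, so the lemma applies there as well.

\end{document}
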